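# Convergence of high-order entropy-stable summation-by-parts discretizations to weak solutions of the compressible Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The recent convergence theory for entropy-stable summation-by-parts (SBP) discretizations of multidimensional compressible flows assumes a smooth exact solution. We remove this assumption for the isentropic Navier–Stokes equations on periodic domains in $d\in\{2,3\}$ dimensions. The schemes use entropy-conservative flux differencing with local diagonal-norm SBP operators of any order, including finite difference and continuous and discontinuous Galerkin operators on curved meshes. An artificial viscosity is required only across large relative jumps of the density. For all initial data of finite energy and every adiabatic exponent $\gamma>d/2$, the numerical solutions exist globally with positive density and converge strongly, along subsequences, to weak solutions in the sense of Lions and Feireisl. The same schemes converge at their design order to smooth solutions, uniformly in the physical viscosity. The earlier convergence proofs for weak solutions known to us concern low-order methods and require $\gamma>3$ in three dimensions. We overcome this restriction by truncating the potential of the momentum.

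**Key words.** summation-by-parts operators, entropy-stable methods, compressible Navier–Stokes equations, weak solutions, effective viscous flux

**AMS subject classification.** 65M12, 65M06, 65M60, 76N06, 35Q30

## 1 Introduction

Flux differencing combines Tadmor's entropy-conservative fluxes [1] with SBP operators and yields schemes of any order that satisfy an entropy inequality [2–5]. One motivation for these schemes is the hope that the entropy bound leads to convergence when the flow is not smooth. The bound alone does not allow passage to the limit in the nonlinear terms, as discussed in [6]. Following Worku, Del Rey Fernández, and Zingg [7], Ranocha [8] proved convergence at order $p$ for general entropy-conservative SBP schemes, and Chen, Liu, and Shu [9] treated entropy-stable discontinuous Galerkin (DG) methods. All three works assume a smooth solution. Wei and Shu [10] obtained strong convergence to discontinuous solutions for a class of damped DG methods, for strictly convex scalar laws.

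For multidimensional compressible flows, a global theory for large data is available when physical viscosity is present. Lions [11] and Feireisl, Novotný, and Petzeltová [12] constructed weak solutions of the isentropic Navier–Stokes equations, and the theory covers all $\gamma>d/2$ [13]. Its numerical counterpart is much narrower. Karper [14] proved convergence of an upwind method with Crouzeix–Raviart velocities for $\gamma>3$; see also [15] and the extension to heat-conducting fluids in [16]. This range excludes all ideal gases, for which $\gamma\le5/3$. For smaller exponents, low-order methods are known to converge to dissipative measure-valued solutions [17, 18], and error estimates hold when a smooth solution exists [19]. Svärd [20] obtained convergence for a modified model. To the best of our knowledge, the result below is the first proof of convergence to weak solutions in the range $\gamma>d/2$, and the first for high-order schemes for any exponent.

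The restriction on $\gamma$ has a specific cause. Compactness of the density is proved by testing the momentum equation with $\nabla\Delta^{-1}b(\rho)$. For small $\gamma$, the function $b$ must be nonlinear. The equation for $b(\rho)$ then contains the numerical dissipation, which is bounded only in $L^1$. This term is multiplied by the potential $\Psi=\Delta^{-1}\operatorname{div}(\rho v)$, which is not bounded. The existence theory avoids the product by removing an artificial diffusion first and an artificial pressure afterwards, whereas a numerical scheme has only the single limit $h\to0$.

We resolve this difficulty by using the transport equation for $\Psi$, which goes back to Lions [11], and applying the chain rule to truncations of $\Psi$. The use of truncations against data in $L^1$ is borrowed from Boccardo and Murat [21]. A second ingredient is averaging on a scale slightly larger than the mesh size, with the bond functions of Hardy [22]. It removes the need for a discrete Helmholtz structure and makes general SBP operators accessible. The last stage of the proof follows Feireisl [13]. The artificial viscosity is of graph type [23], and switching it off below a threshold $h^\alpha$ with $\alpha>1/2$ is in the spirit of Coquel and LeFloch [24].

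### 1.1 Scope and restrictions of this article

As in [8], we study semidiscretizations with collocated diagonal-norm operators on quasi-uniform periodic meshes. The pressure law is isentropic and the viscosities are constant. Uniqueness of weak solutions is unknown, so convergence holds along subsequences and without a rate. The article contains no numerical experiments.

Section 2 introduces the equations and the schemes, and Section 3 states the results. Section 4 contains the proofs. Section 5 verifies the assumptions for standard operators, and Section 6 discusses open problems.

## 2 Problem setting and assumptions

Let $\Omega=(\mathbb R/\mathbb Z)^d$ with $d\in\{2,3\}$, let $T>0$, and set $\Omega_T=(0,T)\times\Omega$. We write $L^aL^b$ for $L^a(0,T;L^b(\Omega))$. Positive constants $c$ and $C$ are independent of $h$ unless they carry the index $h$.

### 2.1 Continuous problem and weak solutions

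We consider
$$
\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad
\partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)+\nabla P(\rho)=\mu\Delta v+\lambda\nabla\operatorname{div}v \tag{2.1}
$$
with $P(\rho)=\rho^\gamma$. The state is $u=(\rho,\rho v)$. The mathematical entropy is the energy
$$
U(u)=\tfrac12\rho|v|^2+H(\rho),\qquad H(\rho)=\frac{\rho^\gamma}{\gamma-1}.
$$

**Assumption 1 (Parameters and data).** We have $\gamma>d/2$, $\mu>0$, and $\lambda\ge0$. The datum $u_0=(\rho_0,m_0)$ satisfies $\rho_0\ge0$, $\rho_0\not\equiv0$, $m_0=0$ where $\rho_0=0$, and $\int U(u_0)<\infty$.

Set $q=2\gamma/(\gamma+1)$, with conjugate exponent $q'=2\gamma/(\gamma-1)$.

**Definition 2.1 (Weak solution).** A pair $(\rho,v)$ with $\rho\ge0$ and $v\in L^2(0,T;H^1)$ is a *finite-energy weak solution* if the following conditions hold.

1. The functions $\rho$ and $\rho v$ are weakly continuous in time with values in $L^\gamma$ and $L^q$. They attain the initial data and satisfy (2.1) in distributions.
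2. For every $b\in C^1([0,\infty))$ with compactly supported derivative,
$$
\partial_tb(\rho)+\operatorname{div}(b(\rho)v)+(\rho b'(\rho)-b(\rho))\operatorname{div}v=0 \tag{2.2}
$$
holds in distributions, with initial value $b(\rho_0)$.
3. For almost every $\tau$,
$$
\int_\Omega U(u(\tau))+\int_0^\tau\!\!\int_\Omega\big(\mu|\nabla v|^2+\lambda(\operatorname{div}v)^2\big)\le\int_\Omega U(u_0).
$$

### 2.2 Summation-by-parts operators

We use nodes $x_i$, which may be duplicated, and a matrix $M=\operatorname{diag}(m_i)$ with inner product $\langle\cdot,\cdot\rangle_M$. Let $x_{ij}$ be the shortest vector from $x_i$ to $x_j$.

**Assumption 2 (Cells and edges).** There is a partition of $\Omega$ into measurable cells $\Omega_i\subset B(x_i,Ch)$ with $|\Omega_i|\ge ch^d$ and $m_i=(1+O(h))|\Omega_i|$. There is a symmetric set of edges $i\sim j$ of length $|x_{ij}|\le Ch$. Any two nodes are joined by a path of at most $C(1+|x_{ij}|/h)$ edges.

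In particular, a ball of radius $Rh$ contains at most $C(1+R)^d$ nodes. We identify a grid function $g$ with the function equal to $g_i$ on $\Omega_i$. On an edge, we write $[g]=g_j-g_i$ and $\{g\}=(g_i+g_j)/2$. We also set
$$
|g|_h^2=h^{d-2}\sum_{i\sim j}|[g]|^2 .
$$

**Assumption 3 (SBP operators of order $p\ge1$).** The matrices $Q_1,\dots,Q_d$ are skew-symmetric and annihilate constants. Their entries are $O(h^{d-1})$ and vanish unless $i\sim j$. The operators $D_m=M^{-1}Q_m$ satisfy
$$
|(D_mg)_i-\partial_mg(x_i)|\le Ch^p\|g\|_{C^{p+1}}
$$
for all $g\in C^{p+1}(\Omega)$.

These are the operators of [8] with a fixed local stencil. Since $D_m$ may annihilate sawtooth modes, the viscous term needs a stabilization.

**Assumption 4 (Viscous stabilization).** There is a fixed number of matrices $Z_k$ that annihilate constants. Their entries are $O(h^{-1})$ and vanish unless $|x_{ij}|\le Ch$. They satisfy $|(Z_kg)_i|\le Ch^p\|g\|_{C^{p+1}}$ for $g\in C^{p+1}(\Omega)$, and for all grid functions
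$$
\sum_m\|D_mg\|_M^2+\sum_k\|Z_kg\|_M^2\ge c|g|_h^2 .
$$

Such matrices always exist; see Lemma 5.1. With $\operatorname{div}_hv=\sum_mD_mv_m$, we define the viscous form and its matrix $A$ by
$$
\mathcal D_h(v,\phi)=\phi^TAv=\mu\sum_m\langle D_mv,D_m\phi\rangle_M+\mu\sum_k\langle Z_kv,Z_k\phi\rangle_M+\lambda\langle\operatorname{div}_hv,\operatorname{div}_h\phi\rangle_M .
$$

### 2.3 Entropy-stable semidiscretizations

We use the entropy-conservative fluxes for polytropic gases [25],
$$
f_m^{\rm num}(u_i,u_j)=\begin{pmatrix}\hat\rho\,\{v_m\}\\ \hat\rho\,\{v_m\}\{v\}+\{P\}e_m\end{pmatrix},\qquad \hat\rho=\frac{[P]}{[H']}.
$$
Since $P'=\rho H''$, the mean $\hat\rho$ extends smoothly to $\rho_i=\rho_j$ and lies between $\rho_i$ and $\rho_j$. The scheme is
$$
m_i\frac{du_i}{dt}+\sum_j\Big(2\sum_m(Q_m)_{ij}f_m^{\rm num}(u_i,u_j)-\nu_{ij}(u_j-u_i)\Big)=-\begin{pmatrix}0\\(Av^h)_i\end{pmatrix}. \tag{2.3}
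$$
Its solution is denoted by $u^h=(\rho^h,\rho^hv^h)$. We set $a_{ij}=\sum_m(Q_m)_{ij}\{v_m\}$, so that
$$
a_{ji}=-a_{ij},\qquad 2\sum_ja_{ij}=m_i(\operatorname{div}_hv^h)_i .
$$
Fix $\alpha\in(1/2,1)$. We call an edge *rough* if $|[\log\rho]|\ge2h^\alpha$.

**Assumption 5 (Artificial viscosity).** The coefficients $\nu_{ij}=\nu_{ji}$ are locally Lipschitz functions of $u^h$ and vanish unless $i\sim j$. They satisfy
$$
0\le\nu_{ij}\le Ch^{d-1}\big(1+\{|v|\}+\{\rho^{(\gamma-1)/2}\}\big),
$$
and $\nu_{ij}\ge2|a_{ij}|+ch^{d-1}$ on rough edges.

High-order accuracy requires in addition the following condition.

**Assumption 5\* (Sensor).** We have $\nu_{ij}=0$ whenever $|[\log\rho]|\le h^\alpha$.

Both assumptions hold for
$$
\nu_{ij}=\min\big\{1,\max\{0,\,h^{-\alpha}|[\log\rho]|-1\}\big\}\,\big(2|a_{ij}|+h^{d-1}\big),\qquad i\sim j. \tag{2.4}
$$

**Assumption 6 (Initial data).** The initial densities are positive. As $h\to0$, we have $\rho^h(0)\to\rho_0$ in $L^\gamma$, $\rho^hv^h(0)\to m_0$ in $L^1$, and
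$$
\limsup_{h\to0}\sum_im_iU(u_i(0))\le\int_\Omega U(u_0).
$$

By Jensen's inequality, one may take the cell averages of $(\rho_0+h,m_0)$.

## 3 Main result

**Theorem 3.1 (Convergence to weak solutions).** *Let Assumptions 1–6 hold. Then (2.3) has a unique solution for all $t\ge0$, and its density is positive. Every sequence $h\to0$ has a subsequence along which*
$$
\rho^h\to\rho\ \text{ in }L^\gamma(\Omega_T),\qquad \rho^hv^h\to\rho v\ \text{ in }L^1(\Omega_T),\qquad v^h\rightharpoonup v\ \text{ in }L^2(\Omega_T),
$$
*where $(\rho,v)$ is a finite-energy weak solution of (2.1).*

The theorem assumes no pointwise bound on the numerical solution and no regularity of the exact one. The data may be unbounded and may contain vacuum. The scheme uses no artificial pressure.

The second result shows that the same schemes retain their order.

**Theorem 3.2 (Convergence to smooth solutions).** *Let Assumptions 2–5 and 5\* hold with $p>d/2$. Let $u\in C^{p+2}([0,T]\times\Omega)$ solve (2.1) with positive density, and initialize (2.3) with its nodal values. Then, for small $h$,*
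$$
\max_{0\le t\le T}\|u^h(t)-u(t)\|_M\le Ch^p .
$$
*The constant and the mesh threshold depend on $u$ only through its $C^{p+2}$ norm and its minimal density. They are uniform for bounded $\mu$ and $\lambda$. If $p>d/2+\alpha$, then all $\nu_{ij}$ vanish on $[0,T]$ for small $h$.*

## 4 Proof of the main theorem

The assumptions of Theorem 3.1 are in force up to Section 4.8. Sections 4.1–4.4 derive approximate differential equations for local averages of $u^h$. Sections 4.5–4.8 pass to the limit in these equations.

### 4.1 Entropy balance and positivity

**Lemma 4.1 (Global solvability and entropy bounds).** *The scheme has a unique global solution with positive density. It satisfies*
$$
\frac d{dt}\sum_im_iU(u_i)+\mathcal D_h(v^h,v^h)+\frac12\sum_{i,j}\nu_{ij}\big([H'][\rho]+\{\rho\}|[v]|^2\big)=0 \tag{4.1}
$$
*and*
$$
\sup_t\int_\Omega U(u^h)+\int_0^T\Big(|v^h|_h^2+\sum_{i,j}\nu_{ij}[H'][\rho]+h\,\big|(\rho^h)^{\gamma/2}\big|_h^2\Big)dt\le C. \tag{4.2}
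$$

*Proof.* The entropy variables are $w=(H'(\rho)-|v|^2/2,\,v)$. Direct computation gives
$$
[w]\cdot f^{\rm num}_m=[Pv_m],\qquad [w]\cdot[u]=[H'][\rho]+\{\rho\}|[v]|^2 .
$$
Multiply (2.3) by $w_i$, sum over $i$, and symmetrize. The flux terms vanish because $Q_m$ has zero row and column sums. This proves (4.1) as long as the densities are positive, and it bounds the first three terms in (4.2).

By the Cauchy–Schwarz inequality, $[\rho^{\gamma/2}]^2\le C[H'][\rho]$. We use this on rough edges, where $\nu_{ij}\ge ch^{d-1}$. On the other edges, $[\rho^{\gamma/2}]^2\le Ch^{2\alpha}\rho_i^\gamma$. Since $2\alpha>1$, the last term in (4.2) is bounded as well.

Now fix $h$. The entropy bound gives $\rho_i\le C_h$. By conservation of mass, some node has density at least $c$, and the velocity at that node is bounded by $C_h$. Hence $\max_i|v_i|\le C_h(1+|v^h|_h)$, which is integrable in time.

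On a rough edge with $\rho_j>\rho_i$, we have
$$
-2a_{ij}\hat\rho+\nu_{ij}[\rho]\ge-2|a_{ij}|\rho_i .
$$
On every other edge, $\hat\rho\le C\rho_i$ and $[\rho]\ge-\rho_i$. It follows that $\dot\rho_i\ge-C_h(1+\max_j|v_j|)\rho_i$. The densities therefore stay away from zero on bounded time intervals, and the solution is global. ∎

### 4.2 Averaging on an intermediate scale

Fix an exponent $s>q'$, with $s<6$ if $d=3$. This is possible because $\gamma>d/2$. Set
$$
L=h^{-\kappa},\qquad\ell=Lh,
$$
where $\kappa\in(0,1/2)$ is chosen in Lemma 4.3. Let $\eta_\ell$ be a standard nonnegative mollifier supported in $B(0,\ell)$. Let $\mathcal N(x)$ be the set of nodes within distance $2\ell$ of $x$. For a grid function $g$, define
$$
\mathcal Ag(x)=\sum_im_ig_i\,\eta_\ell(x-x_i),\qquad
\operatorname{av}|g|(x)=L^{-d}\!\!\sum_{i\in\mathcal N(x)}\!\!|g_i|,\qquad
\operatorname{osc}g(x)=\!\!\max_{i,j\in\mathcal N(x)}\!\!|g_i-g_j|.
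$$
Applying the accuracy assumptions to smooth functions that equal $x-x_i$ near $x_i$ gives
$$
\sum_j(Q_m)_{ij}x_{ij}=m_i(e_m+O(h)),\qquad\sum_j(Z_k)_{ij}x_{ij}=O(h). \tag{4.3}
$$

**Lemma 4.2 (Averages of grid functions).** *Every grid function $g$ satisfies the following estimates.*

*(a) $\|\operatorname{av}|g|\|_{L^r}\le C\|g\|_{L^r}$ for $1\le r\le\infty$, and $|\mathcal Ag-\eta_\ell*g|\le CL^{-1}\operatorname{av}|g|$. In particular, $\mathcal A1=1+O(L^{-1})$.*

*(b) $\|\nabla(\eta_\ell*g)\|_{L^2}\le C|g|_h$ and $\|\mathcal A(D_mg)-\partial_m(\eta_\ell*g)\|_{L^2}\le CL^{-1}|g|_h$.*

*(c) $\|\operatorname{osc}g\|_{L^r}\le CL^{(d+1)/2}h^{1-d/2+d/r}|g|_h$ for $2\le r\le\infty$.*

*Proof.* For (a), note that $\operatorname{av}|g|$ is bounded by a multiple of the mean of $|g|$ over $B(x,3\ell)$. Moreover, $\eta_\ell(x-\cdot)$ varies by $O(\ell^{-d}L^{-1})$ between $x_i$ and any point of $\Omega_i$.

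For (b), points at distance at most $h$ lie in cells joined by a path of bounded length. Hence $\|g(\cdot+y)-g\|_{L^2}\le Ch|g|_h$ for $|y|\le h$. The triangle inequality then gives
$$
\|g(\cdot+y)-g\|_{L^2}\le C\ell|g|_h\qquad\text{for }|y|\le3\ell, \tag{4.4}
$$
which implies the first estimate.

Now fix $x$ and set $\phi=\eta_\ell(x-\cdot)$. Summation and integration by parts yield
$$
\mathcal A(D_mg)(x)-\partial_m(\eta_\ell*g)(x)=-\sum_j(g_j-g(x))\Big(m_j(D_m\phi)_j-\int_{\Omega_j}\partial_m\phi\Big).
$$
By (4.3) and Taylor's theorem, the last bracket is $O(h^{d+1}\ell^{-d-2})$. It vanishes outside $\mathcal N(x)$. The right-hand side is therefore bounded by $Ch\ell^{-2}$ times the mean of $|g(x+y)-g(x)|$ over $|y|\le3\ell$. Now apply (4.4).

For (c), two nodes of $\mathcal N(x)$ are joined by at most $CL$ edges. Thus $(\operatorname{osc}g)^2(x)\le CL\sum|[g]|^2$, where the sum extends over the edges within distance $C\ell$ of $x$. This proves the cases $r=2$ and $r=\infty$, and Hölder's inequality gives the others. ∎

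### 4.3 Bounding the local oscillations

We shall work with the smooth fields
$$
\varrho_h=\mathcal A\rho^h,\qquad\mathbf m_h=\mathcal A(\rho^hv^h),\qquad\mathbf v_h=\eta_\ell*v^h .
$$
Let $\rho^*(x)$ and $v^*(x)$ be the maxima of $\rho_i$ and $|v_i|$ over $\mathcal N(x)$. Define
$$
\zeta=\begin{cases}\rho^*&\text{if }\operatorname{osc}\rho^h>\rho^*/L,\\0&\text{otherwise.}\end{cases}
$$
For $i\in\mathcal N(x)$, we then have
$$
|\rho_i-\varrho_h|\le C(\varrho_h/L+\zeta),\qquad c\varrho_h\le\rho^*\le C\varrho_h+\zeta, \tag{4.5}
$$
and
$$
|v_i-\mathbf v_h|\le\operatorname{osc}v^h,\qquad|\mathbf m_h-\varrho_h\mathbf v_h|\le\varrho_h\operatorname{osc}v^h . \tag{4.6}
$$
The convective consistency errors will be bounded by
$$
\mathcal E=(\varrho_h/L+\zeta)W^2+L\rho^*(\operatorname{osc}v^h)^2,\qquad W=1+v^*+(\rho^*)^{(\gamma-1)/2}.
$$

**Lemma 4.3 (Oscillation bounds).** *If $\kappa$ is small enough, then*
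$$
\|\varrho_h\|_{L^\infty L^\gamma}+\|\mathbf m_h\|_{L^\infty L^q}+\|\mathbf v_h\|_{L^2H^1}+\|v^*\|_{L^2L^s}\le C,
$$
$$
\|\operatorname{osc}v^h\|_{L^2L^s}+\iint_{\Omega_T}(\zeta^\gamma+\mathcal E)\le C/L .
$$

*Proof.* Below, finitely many quantities are bounded by $CL^Ch^c$, with exponents independent of $\kappa$. We choose $\kappa$ so small that each of them is $O(L^{-2})$.

The bounds for $\varrho_h$ and $\mathbf m_h$ follow from (4.2), Hölder's inequality, and Lemma 4.2(a). Lemma 4.2(c) bounds $\operatorname{osc}v^h$, since $1-d/2+d/s>0$.

Let $\langle\mathbf v_h\rangle$ be the spatial mean. Lemma 4.2(b) and the Sobolev inequality give $\|\mathbf v_h-\langle\mathbf v_h\rangle\|_{L^s}\le C|v^h|_h$. We have
$$
\langle\mathbf v_h\rangle\int\varrho_h=\int\mathbf m_h+\int(\varrho_h\mathbf v_h-\mathbf m_h)-\int\varrho_h(\mathbf v_h-\langle\mathbf v_h\rangle)
$$
and $\int\varrho_h\ge c$. With (4.6), this yields $|\langle\mathbf v_h\rangle|\le C(1+|v^h|_h)$. The bounds for $\mathbf v_h$ and for $v^*\le|\mathbf v_h|+\operatorname{osc}v^h$ follow.

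By definition, $\zeta^{\gamma/2}\le CL\operatorname{osc}\big((\rho^h)^{\gamma/2}\big)$. The entropy bound gives $\rho^*\le Ch^{-d/\gamma}$. Hence, by (4.2) and Lemma 4.2(c),
$$
\iint\zeta^\gamma\le CL^{d+3}h,\qquad\iint\rho^*(\operatorname{osc}v^h)^2\le CL^{d+1}h^{2-d/\gamma}. \tag{4.7}
$$
The last exponent is positive because $\gamma>d/2$. Furthermore,
$$
\varrho_h(v^*)^2\le2\mathcal A(\rho^h|v^h|^2)+2\varrho_h(\operatorname{osc}v^h)^2 ,
$$
so $\iint\varrho_hW^2\le C$.

It remains to estimate $\iint\zeta(v^*)^2$. Let $\tilde v(x)$ be the velocity at a node of $\mathcal N(x)$ with maximal density. Then $\int\rho^*|\tilde v|^2\le CL^d$ by the entropy bound. Since $1/\gamma+2/s<1$,
$$
\int\zeta|\tilde v|^2\le CL^{d/2}\Big(\int\zeta(v^*)^2\Big)^{1/2}\le CL^{d/2}\|\zeta\|_{L^\gamma}^{1/2}\|v^*\|_{L^s}.
$$
By (4.7), the time integral of the right-hand side is at most $CL^Ch^{1/(2\gamma)}$. Together with $v^*\le|\tilde v|+\operatorname{osc}v^h$ and (4.7), this completes the estimate of $\mathcal E$. ∎

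### 4.4 Equations for the averages

Define the bond functions
$$
\eta_{ij}(x)=\int_0^1\eta_\ell(x-x_i-\sigma x_{ij})\,d\sigma .
$$
They satisfy $\eta_\ell(x-x_j)-\eta_\ell(x-x_i)=-\operatorname{div}(x_{ij}\eta_{ij})$. Hence, for any antisymmetric edge flux $F_{ij}$,
$$
\sum_{i,j}F_{ij}\,\eta_\ell(x-x_i)=\operatorname{div}\mathbf F,\qquad\mathbf F=\frac12\sum_{i,j}F_{ij}\,x_{ij}\eta_{ij}. \tag{4.8}
$$
We have $\eta_{ij}=\eta_\ell(x-x_i)+O(\ell^{-d}L^{-1})$ when $|x_{ij}|\le Ch$. Thus (4.3) gives
$$
\sum_j(Q_m)_{ij}x_{ij}\eta_{ij}=m_i\eta_\ell(x-x_i)e_m+O(L^{-d-1}),\qquad
m_i\sum_j(Z_k)_{ij}x_{ij}\eta_{ij}=O(L^{-d-1}). \tag{4.9}
$$
Both sums vanish for $i\notin\mathcal N(x)$.

We use the following consequence repeatedly. Fix $x$, and suppose that for some $\Phi\in\mathbb R^d$ and $\epsilon\ge0$,
$$
F_{ij}=2\sum_m(Q_m)_{ij}\Phi_m+O(h^{d-1}\epsilon)
$$
on all edges within $\mathcal N(x)$. Then
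$$
\mathbf F(x)=\Phi+O(|\Phi|/L+\epsilon). \tag{4.10}
$$

**Lemma 4.4 (Consistency).** *We have*
$$
\partial_t\varrho_h+\operatorname{div}\mathbf m_h=\operatorname{div}R^0_h,
$$
$$
\partial_t\mathbf m_h+\operatorname{div}(\mathbf m_h\otimes\mathbf v_h)+\nabla P(\varrho_h)-\mu\Delta\mathbf v_h-\lambda\nabla\operatorname{div}\mathbf v_h=\operatorname{div}R_h, \tag{4.11}
$$
*where $R_h^0\to0$ in $L^1(\Omega_T)$ and $R_h\to0$ in $L^1L^{r_0}$ for some $r_0>1$.*

*Proof.* Multiply (2.3) by $\eta_\ell(x-x_i)$ and sum over $i$. By (4.5) and (4.6), on the edges within $\mathcal N(x)$ each of the quantities
$$
\hat\rho\{v\}-\mathbf m_h,\qquad\hat\rho\{v\}\otimes\{v\}-\mathbf m_h\otimes\mathbf v_h,\qquad\{P\}-P(\varrho_h),\qquad h^{1-d}\nu_{ij}[u]
$$
is bounded by
$$
C(\varrho_h/L+\zeta)W^2+C\rho^*W\operatorname{osc}v^h\le C\mathcal E .
$$
Thus (4.10) gives the convective and pressure terms, with errors $O(\mathcal E)$ in the fluxes.

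By (4.9), the viscous term is the divergence of
$$
\mu\sum_m\mathcal A(D_mv^h)\otimes e_m+\lambda\mathcal A(\operatorname{div}_hv^h)I+O\Big(L^{-1}\sum_m\operatorname{av}|D_mv^h|+L^{-1}\sum_k\operatorname{av}|Z_kv^h|\Big).
$$
By Lemma 4.2 and (4.1), this field differs from $\mu\nabla\mathbf v_h+\lambda\operatorname{div}\mathbf v_h\,I$ by $O(L^{-1})$ in $L^2(\Omega_T)$.

Hence $R_h^0$ and $R_h$ are $O(h^\kappa)$ in $L^1(\Omega_T)$. Every term of $R_h$ is bounded pointwise by $Ch^{-C}(1+\max_i|v_i|^2)$, so $\|R_h\|_{L^1L^\infty}\le Ch^{-C}$. Interpolation gives the claim for $r_0$ close to $1$. ∎

Let $\mathcal B$ be the class of functions $b\in C^2([0,\infty))$ such that $b'$ has compact support and $b''$ vanishes near zero. For $b\in\mathcal B$, set
$$
\beta_b(\rho)=\rho b'(\rho)-b(\rho),\qquad\|b\|_*=\sup\frac{|b''|}{H''},\qquad B_h=\mathcal A\,b(\rho^h).
$$

**Lemma 4.5 (Renormalized equation).** *For $b\in\mathcal B$,*
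$$
\partial_tB_h+\operatorname{div}(B_h\mathbf v_h)+\beta_b(\varrho_h)\operatorname{div}\mathbf v_h=g_h^b+\operatorname{div}R_h^b, \tag{4.12}
$$
*with the following properties.*

*(a) $R_h^b\to0$ in $L^1L^{q'}$.*

*(b) $\limsup_{h\to0}\|g_h^b\|_{L^1(\Omega_T)}\le C\|b\|_*$, with $C$ independent of $b$. If $b$ is convex, then the positive part of $g_h^b$ tends to zero in $L^1(\Omega_T)$.*

*(c) $(B_h-b(\varrho_h))(1+P(\varrho_h))\to0$ in $L^1(\Omega_T)$.*

*Proof.* Write $b(y|x)=b(y)-b(x)-b'(x)(y-x)$. Multiplying the discrete continuity equation by $b'(\rho_i)$ gives the identity
$$
m_i\frac{d}{dt}b(\rho_i)+\sum_j\big(2a_{ij}b(\hat\rho)-\nu_{ij}[b(\rho)]\big)+m_i\beta_b(\rho_i)(\operatorname{div}_hv^h)_i=-\sum_j\varepsilon_{ij},
$$
where
$$
\varepsilon_{ij}=\nu_{ij}\,b(\rho_j|\rho_i)-2a_{ij}\,b(\hat\rho|\rho_i).
$$
Both $|b(\rho_j|\rho_i)|$ and $|b(\hat\rho|\rho_i)|$ are at most $\|b\|_*[H'][\rho]$.

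On a rough edge, $2|a_{ij}|\le\nu_{ij}$. On any other edge, $|b(\hat\rho|\rho_i)|\le C_bh^{2\alpha}$, because $b''$ has compact support. These other edges therefore contribute
$$
\int_0^T\sum|a_{ij}\,b(\hat\rho|\rho_i)|\,dt\le C_bh^{2\alpha-1}\|v^h\|_{L^1(\Omega_T)}\to0 .
$$
Hence (4.2) gives $\limsup\int_0^T\sum|\varepsilon_{ij}|\le C\|b\|_*$.

If $b$ is convex, then $0\le b(\hat\rho|\rho_i)\le b(\rho_j|\rho_i)$. So $\varepsilon_{ij}\ge0$ on rough edges, and the integrated sum of the negative parts tends to zero.

Set $\vartheta=L^{-1}+\min\{1,\zeta\}$. This function tends to zero in $L^r(\Omega_T)$ for every finite $r$. The functions $b$ and $\beta_b$ are Lipschitz and constant for large arguments. By (4.5), they differ by at most $C_b\vartheta$ between $\varrho_h(x)$ and any value in the range of densities on $\mathcal N(x)$. In particular, $|B_h-b(\varrho_h)|\le C_b\vartheta$. Since $\varrho_h\le C\zeta$ where $\zeta>0$,
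$$
\vartheta(1+P(\varrho_h))\le C\big(L^{-1}(1+P(\varrho_h))+\zeta+\zeta^\gamma\big).
$$
This proves (c).

Averaging the discrete identity gives (4.12) with
$$
g_h^b=-\sum_{i,j}\varepsilon_{ij}\,\eta_\ell(x-x_i)+\Big(\beta_b(\varrho_h)\operatorname{div}\mathbf v_h-\mathcal A\big(\beta_b(\rho^h)\operatorname{div}_hv^h\big)\Big).
$$
The last bracket is bounded by
$$
C_b\vartheta\operatorname{av}|\operatorname{div}_hv^h|+C_b\big|\mathcal A(\operatorname{div}_hv^h)-\operatorname{div}\mathbf v_h\big| ,
$$
which tends to zero in $L^1$. This proves (b).

Finally, apply (4.10) with $\Phi=B_h\mathbf v_h$. Where $\zeta=0$, the jump $[b(\rho)]$ vanishes unless $\rho^*\le C_b$. Therefore
$$
|R_h^b|\le C_b\big((1+v^*)\vartheta+\operatorname{osc}v^h+\zeta^{(\gamma-1)/2}\big).
$$
Each term tends to zero in $L^1L^{q'}$ by Lemma 4.3, since $s>q'$ and $q'(\gamma-1)/2=\gamma$. ∎

### 4.5 The potential of the momentum

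By Lemmas 4.3 and 4.4, the fields $\varrho_h$ and $\mathbf m_h$ are equicontinuous in time in a negative Sobolev space. The condition $\gamma>d/2$ means $q>2d/(d+2)$, so $L^\gamma$ and $L^q$ embed compactly into $H^{-1}$. Along a subsequence,
$$
\varrho_h\to\rho,\quad\mathbf m_h\to m\quad\text{in }C([0,T];H^{-1}),\qquad\mathbf v_h\rightharpoonup v\quad\text{in }L^2H^1 .
$$
Together with (4.6), this gives $m=\rho v$ and $\mathbf m_h\otimes\mathbf v_h\to\rho v\otimes v$ in distributions.

A bar will denote a weak limit. We use only countably many functions $b$, so one subsequence serves for all of them.

By (4.12), $B_h$ is bounded in $L^\infty(\Omega_T)$ and $\partial_tB_h$ is bounded in $L^1(0,T;H^{-k})$ for large $k$. Simon's compactness theorem [26] and Lemma 4.5(c) yield
$$
B_h\to\bar b\quad\text{strongly in }L^2W^{-1,q'}, \tag{4.13}
$$
where $\bar b$ is the weak limit of $b(\varrho_h)$. In particular, $B_h\mathbf v_h\rightharpoonup\bar bv$.

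Let $\Delta^{-1}$ act on functions of zero mean, and let $\mathcal R=\Delta^{-1}\nabla\otimes\nabla$. Define
$$
\Psi_h=\Delta^{-1}\operatorname{div}\mathbf m_h,\qquad G_h=P(\varrho_h)-(\mu+\lambda)\operatorname{div}\mathbf v_h,\qquad\mathrm D_h=\partial_t+\mathbf v_h\cdot\nabla .
$$
The sequence $\Psi_h$ is bounded in $L^\infty W^{1,q}$. It converges to $\Psi=\Delta^{-1}\operatorname{div}m$ in $C([0,T];L^2)$.

**Lemma 4.6 (Transport of the potential).** *We have*
$$
\mathrm D_h\Psi_h=-G_h+\mathcal K_h+r_h, \tag{4.14}
$$
*where $r_h\to0$ in $L^1(\Omega_T)$ and $\mathcal K_h$ is bounded in $L^2L^r$ for some $r>1$. For $b\in\mathcal B$ and $\tau\le T$,*
$$
\int_0^\tau\!\!\int_\Omega(\mathcal K_h-\overline{\mathcal K})B_h\to0. \tag{4.15}
$$

*Proof.* Apply $\Delta^{-1}\operatorname{div}$ to (4.11). This gives (4.14) with $r_h=\mathcal R:R_h$ and
$$
\mathcal K_h=\mathbf v_h\cdot\mathcal R\mathbf m_h-\mathcal R:(\mathbf m_h\otimes\mathbf v_h)+\int_\Omega P(\varrho_h).
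$$
The operator $\mathcal R$ is bounded on $L^r$ for $1<r<\infty$. This proves the first two claims, with $1/r=1/q+1/s<1$.

Replace $\mathbf v_h$ in $\mathcal K_h$ by its spatial mollification at a fixed scale $\delta$. Since $H^1$ embeds compactly into $L^s$, the change in $L^2L^r$ tends to zero with $\delta$, uniformly in $h$. The commutator of $\mathcal R$ with a smooth function has order $-1$. The modified sequence is therefore bounded in $L^2W^{1,q}$ for each $\delta$.

By (4.13), it follows that $\int_0^\tau\int\mathcal K_h(B_h-\bar b)\to0$. The weak convergence of $\mathcal K_h$ and $B_h$ now gives (4.15). ∎

The next two subsections rest on the following product rule. Suppose that a bounded function $B$ satisfies $\partial_tB+\operatorname{div}(B\mathbf v_h)=g+\operatorname{div}R$, with $g$ and $R$ bounded for fixed $h$. Let $\Phi\in W^{1,1}(\Omega_T)$, and let $S\in C^1(\mathbb R)$ be Lipschitz. Then, with space-time integrals over $(0,\tau)\times\Omega$,
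$$
\iint BS'(\Phi)\,\mathrm D_h\Phi=\Big[\int_\Omega BS(\Phi)\Big]_0^\tau-\iint gS(\Phi)+\iint S'(\Phi)\,R\cdot\nabla\Phi . \tag{4.16}
$$
We use odd truncations $S_\Lambda$ with $0\le S_\Lambda'\le1$, with $S_\Lambda'=1$ on $[-\Lambda,\Lambda]$, and with $S_\Lambda'=0$ outside $[-2\Lambda,2\Lambda]$. They satisfy $|S_\Lambda|\le2\Lambda$.

We also fix a smooth, concave, nondecreasing function $T_1$ with $T_1(z)=z$ for $z\le1$ and $T_1(z)=2$ for $z\ge3$. For $k>0$, set $T_k(z)=kT_1(z/k)$. Then $T_k\in\mathcal B$ and
$$
\|T_k\|_*\le Ck^{1-\gamma},\qquad|\beta_{T_k}(z)|\le T_k(z)\,\mathbf 1_{\{z\ge k\}}. \tag{4.17}
$$

### 4.6 Equi-integrability of the pressure

**Lemma 4.7 (No concentration).** *The sequence $P(\varrho_h)$ is equi-integrable on $\Omega_T$.*

*Proof.* Write (4.14) as $\mathrm D_h\Psi_h=-P(\varrho_h)+J_h$. The sequence $J_h=(\mu+\lambda)\operatorname{div}\mathbf v_h+\mathcal K_h+r_h$ is equi-integrable.

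*Large values of the potential.* Apply (4.16) with $B=1$, $g=\operatorname{div}\mathbf v_h$, $R=0$, $\Phi=\Psi_h$, and $S(z)=z-S_\Lambda(z)$. This gives
$$
\iint(1-S_\Lambda'(\Psi_h))P(\varrho_h)\le\iint_{\{|\Psi_h|\ge\Lambda\}}\big(|J_h|+|\Psi_h||\operatorname{div}\mathbf v_h|\big)+2\sup_t\int_{\{|\Psi_h|\ge\Lambda\}}|\Psi_h| . \tag{4.18}
$$
Since $\Psi_h$ converges in $C([0,T];L^2)$, the right-hand side tends to zero as $\Lambda\to\infty$, uniformly along the sequence.

*Bounded values of the potential.* Take $b=T_k/k$ with $k\ge1$. Then $0\le B_h\le C$ and $\sup_t\|B_h\|_{L^1}\le C/k$. By Lemma 4.5(b) and (4.17), the function $g=g_h^b-\beta_b(\varrho_h)\operatorname{div}\mathbf v_h$ satisfies
$$
\limsup_{h\to0}\|g\|_{L^1}\le Ck^{-\gamma}+Ck^{-\gamma/2}.
$$
Apply (4.16) with $B=B_h$, $\Phi=\Psi_h$, and $S=S_\Lambda$. The last term there tends to zero, because $R_h^b\to0$ in $L^1L^{q'}$ and $\nabla\Psi_h$ is bounded in $L^\infty L^q$. Thus
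$$
\limsup_{h\to0}\iint B_hS_\Lambda'(\Psi_h)P(\varrho_h)\le\limsup_{h\to0}\iint B_h|J_h|+C\Lambda\big(k^{-1}+k^{-\gamma/2}\big). \tag{4.19}
$$
For fixed $\Lambda$, the right-hand side tends to zero as $k\to\infty$.

Finally, $b\ge1$ on $[k,\infty)$. By Lemma 4.5(c),
$$
\iint_{\{\varrho_h\ge k\}}P(\varrho_h)\le\iint B_hS_\Lambda'(\Psi_h)P(\varrho_h)+C\iint(1-S_\Lambda'(\Psi_h))P(\varrho_h)+o(1).
$$
Let $h\to0$, then $k\to\infty$, and then $\Lambda\to\infty$. By (4.18) and (4.19), the limit is zero. ∎

We may therefore assume that $P(\varrho_h)\rightharpoonup\bar P$ and $G_h\rightharpoonup\bar G$ in $L^1(\Omega_T)$.

### 4.7 The effective viscous flux

**Lemma 4.8 (Weak continuity of the effective flux).** *For $b\in\mathcal B$ and $\tau\le T$,*
$$
\int_0^\tau\!\!\int_\Omega\big(\overline{Pb}-\bar P\,\bar b\big)=(\mu+\lambda)\int_0^\tau\!\!\int_\Omega\big(\overline{b\operatorname{div}v}-\bar b\operatorname{div}v\big). \tag{4.20}
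$$

*Proof.* The gradients $\nabla\Psi_h=\mathcal R\mathbf m_h$ converge in $C([0,T];H^{-1})$. We can thus pass to the limit in (4.14) and obtain
$$
\partial_t\Psi+v\cdot\nabla\Psi=-\bar G+\overline{\mathcal K}.
$$
In particular, $\Psi\in W^{1,1}(\Omega_T)$. The difference $\Phi_h=\Psi_h-\Psi$ satisfies
$$
\mathrm D_h\Phi_h=-(G_h-\bar G)+(\mathcal K_h-\overline{\mathcal K})-(\mathbf v_h-v)\cdot\nabla\Psi+r_h . \tag{4.21}
$$
The right-hand side is equi-integrable by Lemmas 4.6 and 4.7.

Apply (4.16) with $B=B_h$, $\Phi=\Phi_h$, and $S=S_\Lambda$, now for small $\Lambda$. The function $g$ is bounded in $L^1$, and the term with $R_h^b$ tends to zero as before. Hence
$$
\limsup_{h\to0}\Big|\iint B_hS_\Lambda'(\Phi_h)\,\mathrm D_h\Phi_h\Big|\le C_b\Lambda .
$$
For fixed $\Lambda$, the measure of $\{|\Phi_h|>\Lambda\}$ tends to zero. By equi-integrability, the factor $S_\Lambda'(\Phi_h)$ can be dropped. Letting $\Lambda\to0$ gives $\iint B_h\mathrm D_h\Phi_h\to0$.

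Now multiply (4.21) by $B_h$ and integrate. The commutator term tends to zero by (4.15). The next term tends to zero because $B_h(\mathbf v_h-v)\rightharpoonup0$ in $L^2L^s$ and $\nabla\Psi\in L^\infty L^q$. It follows that $\iint(G_h-\bar G)B_h\to0$.

The difference $B_h-b(\varrho_h)$ is bounded and tends to zero in measure. We may therefore replace $B_h$ by $b(\varrho_h)$, which proves (4.20). ∎

### 4.8 Strong convergence of the density

The remaining argument follows [13, Chapter 6]. We give the details because the numerical dissipation leaves an additional measure in the limit equations. Throughout, $k\ge1$ is an integer.

**Lemma 4.9 (Renormalization of the limit).** *We have $\overline{T_k}-T_k(\rho)\to0$ in $L^2(\Omega_T)$ as $k\to\infty$, and $(\rho,v)$ satisfies (2.2).*

*Proof.* Convexity of $P$ and concavity of $T_k$ give $\bar P\ge P(\rho)$ and $\overline{T_k}\le T_k(\rho)$. Moreover,
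$$
|T_k(y)-T_k(z)|^{\gamma+1}\le(P(y)-P(z))(T_k(y)-T_k(z)).
$$
Consequently, for each $\tau\le T$,
$$
\limsup_{h\to0}\int_0^\tau\!\!\int_\Omega|T_k(\varrho_h)-T_k(\rho)|^{\gamma+1}\le\int_0^\tau\!\!\int_\Omega\big(\overline{PT_k}-\bar P\,\overline{T_k}\big). \tag{4.22}
$$
By (4.20), the right-hand side is at most $C\limsup_h\|T_k(\varrho_h)-T_k(\rho)\|_{L^2}$. Since $\gamma+1>2$, we conclude that
$$
\limsup_{h\to0}\|T_k(\varrho_h)-T_k(\rho)\|_{L^{\gamma+1}}+\|\overline{T_k}-T_k(\rho)\|_{L^{\gamma+1}}\le C \tag{4.23}
$$
uniformly in $k$. Both $\overline{T_k}$ and $T_k(\rho)$ lie within $Ck^{1-\gamma}$ of $\rho$ in $L^1$. Interpolation proves the first claim.

Passing to the limit in (4.12) gives
$$
\partial_t\overline{T_k}+\operatorname{div}(\overline{T_k}v)=-F_k+\sigma_k,\qquad F_k=\overline{\beta_{T_k}\operatorname{div}v}.
$$
Here $\sigma_k$ is a measure of total variation at most $Ck^{1-\gamma}$. To include the initial condition, extend $\overline{T_k}$ to $t<0$ by $T_k(\rho_0)$, and extend $v$ and $F_k$ by zero.

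Let $b\in C^1$ with $b'$ supported in $[0,K]$. Mollify the equation in space and apply the chain rule in time. The DiPerna–Lions lemma [27] states that the resulting commutator tends to zero in $L^1$ for a bounded function and a velocity in $L^2H^1$. We obtain
$$
\partial_tb(\overline{T_k})+\operatorname{div}(b(\overline{T_k})v)+\beta_b(\overline{T_k})\operatorname{div}v=-b'(\overline{T_k})F_k+\sigma_k' ,
$$
where the measure $\sigma_k'$ has total variation at most $C_bk^{1-\gamma}$.

By weak lower semicontinuity,
$$
\|b'(\overline{T_k})F_k\|_{L^1}\le C_b\limsup_{h\to0}\|\beta_{T_k}(\varrho_h)\|_{L^2(\{\overline{T_k}\le K\})}.
$$
By (4.17), the function $\beta_{T_k}(\varrho_h)$ is $O(k^{1-\gamma})$ in $L^1$. On $\{\overline{T_k}\le K\}$, it is bounded by $|T_k(\varrho_h)-\overline{T_k}|+K$, which is controlled in $L^{\gamma+1}$ by (4.23). By interpolation, the right-hand side tends to zero as $k\to\infty$. This gives (2.2). ∎

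*Proof of Theorem 3.1.* Define
$$
b_k(z)=-z\int_z^\infty\frac{T_k(y)-T_{1/k}(y)}{y^2}\,dy .
$$
Then $b_k\in\mathcal B$, and
$$
\beta_{b_k}=T_k-T_{1/k},\qquad b_k''(z)=\frac{T_k'(z)-T_{1/k}'(z)}{z}\ge0 .
$$
Integrate (4.12) for $b_k$ over $(0,\tau)\times\Omega$, use the convex case of Lemma 4.5(b), and pass to the limit. Subtract the integrated equation (2.2). The initial terms cancel by Assumption 6. Since $0\le T_{1/k}\le2/k$, we obtain for almost every $\tau$
$$
\int_\Omega\big(\overline{b_k}-b_k(\rho)\big)(\tau)\le\int_0^\tau\!\!\int_\Omega\big(T_k(\rho)\operatorname{div}v-\overline{T_k\operatorname{div}v}\big)+\frac Ck .
$$
By (4.20) and (4.22), replacing $\overline{T_k\operatorname{div}v}$ by $\overline{T_k}\operatorname{div}v$ can only increase the right-hand side. Lemma 4.9 then gives
$$
\iint_{\Omega_T}\big(\overline{b_k}-b_k(\rho)\big)\to0\qquad(k\to\infty).
$$
The integrand is the mean of $b_k(\cdot\,|\rho)$ with respect to the Young measure of $\varrho_h$. The functions $b_k''$ increase to $1/z$. By monotone convergence, this Young measure is a Dirac mass almost everywhere.

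Thus $\varrho_h\to\rho$ in measure, and in $L^\gamma(\Omega_T)$ by Lemma 4.7. In particular, $\bar P=P(\rho)$. Lemma 4.4 now shows that $(\rho,v)$ solves (2.1) with the prescribed initial data.

For the energy inequality, Jensen's inequality gives
$$
U(\varrho_h,\mathbf m_h)\le(1+C/L)\,\mathcal AU(u^h),\qquad\|\mathcal Ag\|_{L^2}^2\le(1+C/L)\|g\|_M^2 .
$$
By Lemma 4.2(b), $\mathcal A(D_mv^h)\rightharpoonup\partial_mv$ in $L^2$. The energy inequality follows from (4.1), Assumption 6, and weak lower semicontinuity.

It remains to return to the nodal values. By (4.5), (4.6), and Lemma 4.3,
$$
\|\rho^h-\varrho_h\|_{L^\gamma(\Omega_T)}+\|v^h-\mathbf v_h\|_{L^2(\Omega_T)}+\|\rho^hv^h-\varrho_h\mathbf v_h\|_{L^1(\Omega_T)}\to0 .
$$
The three integrals $\iint\varrho_h|\mathbf v_h|^2$, $\iint\varrho_h\mathbf v_h\cdot v$, and $\iint\varrho_h|v|^2$ all converge to $\iint\rho|v|^2$. For the first two, replace $\varrho_h\mathbf v_h$ by $\mathbf m_h$, using (4.6) and (4.7). For the third, use the weak-$*$ convergence of $\varrho_h$ in $L^\infty L^\gamma$. Hence $\iint\varrho_h|\mathbf v_h-v|^2\to0$, and therefore $\varrho_h\mathbf v_h\to\rho v$ in $L^1(\Omega_T)$. ∎

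### 4.9 Smooth solutions

*Proof of Theorem 3.2.* Let $e=u^h-u$, $w=U'(u)$, and $w^h=U'(u^h)$ at the nodes. The discrete relative entropy is
$$
E_h=\sum_im_i\big(U(u^h_i)-U(u_i)-w_i\cdot e_i\big).
$$
We first work on a time interval on which the numerical states stay in a fixed compact convex set of positive densities that contains a neighborhood of the range of $u$. There, $E_h$ is comparable to $\|e\|_M^2$.

Let $\mathcal F(u^h)_i=-2m_i^{-1}\sum_{m,j}(Q_m)_{ij}f^{\rm num}_m(u_i^h,u_j^h)$, and let $f$ be the inviscid flux of (2.1). We use the following two estimates of Ranocha [8, Lemmas 4.3, 4.5, 4.6, and 4.8]. They hold for local SBP operators and smooth, symmetric, consistent, entropy-conservative fluxes:
$$
\mathcal F(u)=-\operatorname{div}f(u)+O(h^p),\qquad
\langle w^h-w,\mathcal F(u^h)\rangle_M-\langle U''(u)e,\mathcal F(u)\rangle_M\le CE_h .
$$
Set $\phi=v^h-v$ and $\mathcal Lv=\mu\Delta v+\lambda\nabla\operatorname{div}v$. Differentiate $E_h$ and use $w^h-w-U''(u)e=O(|e|^2)$. This gives
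$$
\frac{dE_h}{dt}\le CE_h+Ch^pE_h^{1/2}-\mathcal D_h(v^h,\phi)-\langle\mathcal Lv,\phi\rangle_M-\frac12\sum_{i,j}\nu_{ij}[w^h-w]\cdot[u^h].
$$
If $\nu_{ij}>0$, Assumption 5\* implies $|[u^h]|\ge ch^\alpha$. Since $|[w]|\le Ch$, for small $h$ we have
$$
[w^h-w]\cdot[u^h]\ge c|[u^h]|^2-Ch|[u^h]|\ge0 .
$$
Summation by parts and the accuracy of $D_m$ and $Z_k$ give
$$
|\mathcal D_h(v,\phi)+\langle\mathcal Lv,\phi\rangle_M|\le Ch^p\big(\mathcal D_h(\phi,\phi)^{1/2}+\|\phi\|_M\big),
$$
uniformly for bounded viscosities. Since $\mathcal D_h(v^h,\phi)=\mathcal D_h(\phi,\phi)+\mathcal D_h(v,\phi)$, we obtain $dE_h/dt\le CE_h+Ch^{2p}$.

Gronwall's inequality yields $\|e\|_M\le Ch^p$, and hence $\max_i|e_i|\le Ch^{p-d/2}$. For $p>d/2$, a continuation argument extends the estimate to $[0,T]$. If $p>d/2+\alpha$, then $|[\log\rho^h]|\le C(h+h^{p-d/2})\le h^\alpha$ for small $h$, so all $\nu_{ij}$ vanish. ∎

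## 5 Applications

Assumption 3 holds for periodic central finite differences and for the continuous and discontinuous element-based SBP operators listed in [8, Remark 2.4]. For smooth curvilinear grids, it is verified in [8, Appendix B].

Assumption 2 only asks that the weights represent local volumes. For finite differences, take the usual cubes. For quasi-uniform, shape-regular elements with positive weights, split each element into parts with volumes proportional to its weights, and merge the parts that belong to a shared node. On curved elements, the quadrature must reproduce the element volume up to a relative error $O(h)$. In all cases, one may take as edges all pairs of nodes within a sufficiently large fixed multiple of $h$.

**Lemma 5.1 (Existence of a stabilization).** *Under Assumptions 2 and 3, there are matrices satisfying Assumption 4.*

*Proof.* For a multi-index $a$, let $D^a=D_1^{a_1}\cdots D_d^{a_d}$. If $j$ is the $k$-th neighbor of $i$, set
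$$
(Z_kg)_i=\frac1h\Big(g_j-\sum_{|a|\le p}\frac{(D^ag)_i}{a!}\,x_{ij}^a\Big). \tag{5.1}
$$
If $i$ has fewer than $k$ neighbors, set $(Z_kg)_i=0$. These matrices are local, have entries $O(h^{-1})$, and annihilate constants.

Applying Assumption 3 to local Taylor polynomials shows that $D_mg-\partial_mg=O(h^{n-1})$ for $g\in C^n$ and $2\le n\le p+1$. By induction, $D^ag-\partial^ag=O(h^{p+1-|a|})$ for $g\in C^{p+1}$ and $|a|\le p$. Taylor's theorem then gives $Z_kg=O(h^p)$.

For coercivity, solve (5.1) for $g_j-g_i$ and use
$$
\|D^ag\|_M\le Ch^{1-|a|}\sum_m\|D_mg\|_M\qquad\text{for }|a|\ge1 . \qquad ∎
$$

Simpler choices are often available. On a uniform grid, let $D_m$ be the second-order central difference, and let $\partial_m^\pm$ be the one-sided differences. Then $Z_m=\frac h2\partial_m^+\partial_m^-$ satisfies Assumption 4 with $p=1$ and produces the standard compact Laplacian. With $\nu_{ij}=2|a_{ij}|+h^{d-1}$ on all edges, (2.3) is a first-order finite volume method, to which Theorem 3.1 applies.

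**Corollary 5.2 (High-order schemes for ideal gases).** *Let the operators satisfy Assumptions 2 and 3 with $p\ge2$. Use the artificial viscosity (2.4) and the stabilization (5.1). Then both Theorem 3.1 and Theorem 3.2 apply to (2.3). This covers every $\gamma>1$ in two dimensions and monatomic gases, $\gamma=5/3$, in three dimensions.*

## 6 Summary and discussion

We have proved that entropy-stable flux differencing schemes of arbitrary order converge to weak solutions of the multidimensional isentropic Navier–Stokes equations for arbitrary data of finite energy. The result holds on the range $\gamma>d/2$ of the Lions–Feireisl theory. Several points deserve comment.

*The role of the truncation.* A large truncation level in Lemma 4.7 excludes concentrations of the pressure. A small level in Lemma 4.8 excludes the contribution of the numerical dissipation to the effective viscous flux. Neither step needs the dissipation to vanish or the potential to be bounded. Sections 4.5–4.8 use only the conclusions of Lemmas 4.3–4.5 and the discrete energy inequality, so they apply to any other approximation with these properties.

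*The role of the artificial viscosity.* It provides positivity, the weak bound on density jumps in (4.2), and the sign in Lemma 4.5(b). We do not know whether convergence to weak solutions holds with dissipation at element interfaces only.

*The condition on the exponent.* The inequality $\gamma>d/2$ enters through the choice of $s$, the estimate (4.7), and the compact embedding of $L^q$ into $H^{-1}$. The value $\gamma=7/5$ in three dimensions lies outside this range, as it does for the existence theory in [12, 13].

*Further extensions.* Temperature-dependent flows require compactness of the temperature and a treatment of variable viscosity. Solid walls require a localized version of Section 4.5 and an estimate of the pressure up to the boundary. These cases and the analysis of time integration remain open for the schemes considered here.
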